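\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\mni}{\medskip\noindent}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\hgt}{ht}

\title[Fano Complete Intersections in Every Characteristic]
{Weak Approximation and Very Free Curves for Fano Complete
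Intersections in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over an algebraically closed field $k$ of any characteristic, we prove
that every smooth Fano complete intersection in projective space is
separably rationally connected. Over the function field of a
$k$-curve, we prove that every smooth Fano complete intersection
satisfies weak approximation at all places. Starr, Tian and Zong
proved weak approximation when the Fano index is $\geq 2$, the
characteristic exceeds the degrees, and the places have (strong)
potentially good reduction. We remove all three hypotheses.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results} \label{sec-int}

\mni
Weak approximation asks for global solutions of polynomial equations
with prescribed Taylor expansions. We begin with the terminology; a
reader who knows it can go directly to Theorems \ref{thm-WA} and
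\ref{thm-SRC}.

\mni
Throughout, $k$ is an algebraically closed field of characteristic
$p\geq 0$. A \textbf{complete intersection of type} $(d_1,\dots,d_c)$
in $\PP^n$ is the zero scheme of forms $F=(F_1,\dots,F_c)$ of these
degrees, flat over the base of relative dimension $m=n-c\geq 1$. Its
\textbf{Fano index} is
$$
i=n+1-(d_1+\dots+d_c).
$$
A smooth complete intersection over a field has canonical bundle
$\OO(-i)$, so it is Fano exactly when $i\geq 1$.

\subsection{Weak Approximation at All Places}

\mni
Let $B$ be a smooth, connected $k$-curve with function field $K$, and
let $K_v$ denote the completion at a place $v$. A projective
$B$-scheme $X_B$ with generic fiber $X$ satisfies \textbf{weak
approximation} at a finite set $\Sigma$ of places if $X(K)$ is dense in
$\prod_{v\in\Sigma}X(K_v)$. For $\Sigma\subset B$, this says that
formal sections at the points of $\Sigma$ can be matched to any order
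by one section over $B$.

\begin{thm}[Weak Approximation at All Places] \label{thm-WA}
Let $X_B\subset B\times\PP^n_k$ be a complete intersection with smooth
generic fiber. If the Fano index is $\geq 1$, then weak approximation
holds at every finite set of places. There is no hypothesis on the
characteristic.
\end{thm}

\mni
The hypothesis on the index is that of the Tsen--Lang theorem, which
gives one $K$-point. In characteristic $0$, weak approximation for
rationally connected varieties was proved by Hassett and Tschinkel at
places of good reduction, \cite{HT}, and by Tian and Zong at places of
(strong) potentially good reduction, \cite{TZ}. In positive
characteristic, the result that we improve is the following.

\begin{thm}\cite{STZ} \label{thm-STZ}
If $i\geq 2$ and $p>\max(d_1,\dots,d_c)$, then $X_B$ satisfies weak
approximation at the places of (strong) potentially good reduction as
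a complete intersection.
\end{thm}

\subsection{Separable Rational Connectedness}

\mni
A morphism $f:\PP^1\to X$ to a smooth projective variety is
\textbf{very free} if $f^*T_X$ is ample. The variety is
\textbf{separably rationally connected} if it has such a morphism.
Most of this paper is the proof of the next theorem.

\begin{thm}[Very Free Curves on Complete Intersections] \label{thm-SRC}
Every smooth complete intersection in $\PP^n_k$ of Fano index $\geq 1$
is separably rationally connected.
\end{thm}

\mni
The range is optimal, since the canonical bundle is effective when
$i\leq 0$. Koll\'ar asked whether every smooth Fano variety is
separably rationally connected, \cite{K}. Waldron and Witaszek gave a
counterexample in characteristic $2$, \cite{WW}. For hypersurfaces the
question is \cite[Question 1.1]{BMR}; see also \cite[Example 3.4]{LT}.

\mni
Theorem \ref{thm-SRC} was proved for a \emph{general} complete
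intersection by Zhu, Chen--Zhu and Tian, \cite{Zhu}, \cite{CZ},
\cite{Tian}. For every smooth one, Starr, Tian and Zong proved it when
$i\geq2$ and $p>\max(d_1,\dots,d_c)$, and also for hypersurfaces of
index $1$ and degree $d<p$ with $p\nmid\binom{2d}{d}-2^d$, \cite{STZ};
see also \cite{ST}. Beheshti, Mukhopadhyay and Riedl treated further
cases, including hypersurfaces with $d\leq\min(p,(n+1)/2)$ and quartics
with $n\geq 12$, \cite{BMR}. Curves of low degree cannot suffice in
general: Cheng showed that the least degree of a free curve has no
bound linear in $n$, \cite{Cheng}.

\begin{prob}
Give an explicit bound, depending only on $n$, for the least degree of
a very free curve in Theorem \ref{thm-SRC}.
\end{prob}

\begin{rmk} \label{rmk-ST}
Starr and Tian have announced weak approximation at all places for
separably rationally connected varieties; see \cite{CT} and \cite{XX}.
We claim no priority for that implication. Their work is unpublished,
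so Section \ref{sec-WA} proves the case that we need. It combines the
degeneration of a multisection from \cite{GHS} and \cite{dJS} with the
idea of Jie Xu and Zheng Xu, \cite{XX}, of extending a rational map on
a surface germ to a global deformation.
\end{rmk}

\subsection{Jets, Bubbles and Stability}

\mni
Theorem \ref{thm-SRC} is known in characteristic $0$, \cite{KMM}. It is
also known for linear spaces and for $m\leq 2$, where $X$ is rational.
Thus, \emph{from here through Section \ref{sec-SRC}}, we assume that
$p>0$ and that $X\subset\PP^n_k$ is a smooth Fano complete intersection
with $m\geq 3$, $c\geq1$ and all $d_l\geq 2$.

\mni
Let $\pi:J_r\to X$ be the variety of \textbf{$r$-jets}, i.e., of
morphisms $\Spec k[\tau]/(\tau^{r+1})\to X$. For a curve $f(w)$ with a
coordinate $w$, denote by $j_rf(w)$ the jet $f(w+\tau)$. Its
coordinates are the Hasse derivatives of $f$.

\begin{thm}[Rational Curves with General Jets] \label{thm-jets}
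For every dense open $U\subset J_r$ there is a morphism $g:\PP^1\to X$
with $j_rg(w)\in U$ for all but finitely many $w$.
\end{thm}

\mni
The proof rests on the divergence of the harmonic series formed from
the weights of jet coordinates. This series occurs in the work of Green
and Griffiths, \cite{GG}. Its use for constructing rational curves
comes from the weighted jet method of Guo, Xie and their collaborators,
\cite{DGG}. Here we combine it with semistability to rule out every
differential equation for the curves.

\begin{defn} \label{defn-bubble}
Let $\kappa\supset k$ be algebraically closed. A \textbf{bubble} of
\textbf{degree} $\delta\geq1$ is a solution
$\Psi\in\kappa[[t,a]]^{n+1}$ of $F=0$ whose coordinates have no common
factor, with $\Psi(t,0)=t^\delta\gamma(t)$ and $\gamma(0)\neq0$. It is
\textbf{generic} if, for every $r$, the $r$-jet of the arc $[\gamma]$
at $t=0$ lies over the generic point of $J_r$.
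\end{defn}

\begin{thm}[Existence of Bubbles] \label{thm-bubble}
There exists a generic bubble.
\end{thm}

\mni
We start with a curve as in Theorem \ref{thm-jets} and add bubbles one
at a time. The curve may be obstructed, but Krull's theorem bounds the
number of bubbles that fail to deform, as in the smoothing of combs,
\cite[II.7.9]{K}. Semistability of the cotangent bundle, which Tian
brought to this problem in \cite{Tian}, lets us choose the bubbles so
that the largest summands of $f^*\Omega_X$ decrease. Eventually all
summands are negative.

\mni
\textbf{Notation.} The Picard group of $X$ is $\ZZ\cdot\OO(1)$. The
\textbf{degree} of a coherent sheaf is its first Chern class in $\ZZ$,
and $\mu(E)$ denotes the slope. Put $\mu=i/m$, so that
$\mu(\Omega_X)=-\mu$. For $q$ a power of $p$, the pullback of $E$ by the
$q$-power Frobenius is $E^{(q)}$. Split the coordinates as
$y=(x_0,\dots,x_m)$ and $z=(x_{m+1},\dots,x_n)$, and put
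$$
\Delta=\det(\partial F/\partial z),\quad
X^\circ=\{x_0\Delta\neq0\},\quad \xi=(x_1/x_0,\dots,x_m/x_0).
$$
Then $\xi:X^\circ\to\Af^m$ is \'etale. After a general linear change of
coordinates, $X^\circ$ contains any given finite set of points.

\section{Proof of Theorem \ref{thm-jets}} \label{sec-jets}

\begin{lem} \label{lem-ss}
The bundle $\Omega_X$ is semistable. Frobenius pullbacks, tensor
products, symmetric powers and exterior powers of semistable bundles on
$X$ are semistable.
\end{lem}

\begin{proof}
This is known, cf.\ \cite{Tian}; we recall the argument. The cokernel
$\mc{P}$ of the Jacobian matrix
$\bigoplus_l\OO_X(-d_l)\to\OO_X(-1)^{n+1}$ is an extension
\begin{equation} \label{eq-P}
0\to\Omega_X\to\mc{P}\to\OO_X\to0.
\end{equation}
For $0<s<m$, the Koszul complex with divided powers is a resolution of
$\bigwedge^s\mc{P}$ of length $s$ by sums of line bundles, beginning
with $\bigwedge^s(\OO_X(-1)^{n+1})$. Line bundles on $X$ have no
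cohomology in degrees $1,\dots,m-1$. Hence $(\bigwedge^s\mc{P})(b)$ has
no sections for $b<s$. Thus a subsheaf of $\Omega_X$ of rank $s$ has
slope $\leq-1$, and $-1\leq-\mu$ because $i\leq m$.

Since $\mu_{\max}(\Omega_X)<0$, Frobenius pullback preserves
semistability, \cite[Theorem 2.1]{MR}. Tensor products of strongly
semistable bundles are semistable, \cite[Theorem 3.23]{RR}; see also
\cite{Langer}. Symmetric and exterior powers are quotients of tensor
powers with the same slope.
\end{proof}

\begin{lem} \label{lem-ODE}
Let $G$ be a nonzero polynomial on the space of $r$-jets of $\Af^m$.
There is $\epsilon>0$ such that, for all $N>r$, the locus of
$\xi\in(k[w]/w^N)^m$ with $G(j_r\xi)\equiv0\pmod{w^{N-r}}$ has
dimension at most $mN-\epsilon(N-r)$.
\end{lem}

\begin{proof}
We may assume that $G$ has degree $d\geq1$. Choose $v\in k[w]^m$ of
degree $\leq r$ such that the top degree form of $G$ is nonzero at
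$j_rv(0)$. Let $q>r$ be a power of $p$. Hasse derivatives of order
$\leq r$ are $k[w^q]$-linear. Thus, for fixed $\xi$ and for
$\phi\in k[w^q]$, the expression $G(j_r(\xi+\phi v))$ is a polynomial of
degree $d$ in $\phi$ whose leading coefficient is a unit of $k[[w]]$.
If it vanishes modulo $w^{N-r}$, then $\phi$ agrees with one of the $d$
roots to order $\geq(N-r)/d$. So this happens for at most $d$
polynomials $\phi$ of degree $<(N-r)/d$. Therefore the locus has finite
intersection with every coset of a linear subspace of dimension
$\geq(N-r)/dq$.
\end{proof}

\mni
Fix $e\geq1$. Polynomials $f(w)=x+f_1w+\dots+f_ew^e$ with $[x]\in X$,
up to a common scalar, are parameterized by the relative spectrum of
$$
\mc{A}=\operatorname{Sym}\Big(\bigoplus_{j=1}^e\OO_X(-1)^{n+1}\Big).
$$
Grade $\mc{A}$ by giving the $j$th summand weight $j$. For
$1\leq j\leq d_le$, the coefficient of $w^j$ in $F_l(f)$ is a map
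$F_{l,j}:\OO_X(-d_l)\to\mc{A}_j$. For a finitely generated graded
$\mc{A}$-module $\mc{M}$, put
$$
\Rk_{\mc{M}}(\tau)=\sum_s\rk(\mc{M}_s)\tau^s,\qquad
\Deg_{\mc{M}}(\tau)=\sum_s\deg(\mc{M}_s)\tau^s.
$$
The module $\mc{M}$ comes from a finitely generated bigraded module
over a polynomial ring. By the Hilbert--Serre theorem the coefficients
have polynomial growth, so both series converge for $0<\tau<1$. When
$\Rk_{\mc{M}}\neq0$, define the \textbf{height}
$$
\hgt(\mc{M})=\limsup_{\tau\to1^-}\
-(1-\tau)\frac{\Deg_{\mc{M}}(\tau)}{\Rk_{\mc{M}}(\tau)}.
$$
Counting monomials gives $\hgt(\mc{A})=(n+1)\sum_{j\leq e}1/j$. Call a
graded quotient algebra $\mc{B}$ of $\mc{A}$ \textbf{integral} if it is
a sheaf of domains with $\mc{B}_0=\OO_X$.

\begin{lem} \label{lem-cut}
There is an integral quotient $\mc{B}$ in which all $F_{l,j}$ vanish,
with $\hgt(\mc{B})\geq i\log e-O(1)$. The implied constant is
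independent of $e$.
\end{lem}

\begin{proof}
Let $\mc{B}$ be an integral quotient in which $F_{l,j}\neq0$, and let
$\mc{M}=\mc{B}/(F_{l,j})$. The exact sequences
$0\to\mc{B}_{s-j}(-d_l)\to\mc{B}_s\to\mc{M}_s\to0$ give
$$
\Rk_{\mc{M}}=(1-\tau^j)\Rk_{\mc{B}},\qquad
\Deg_{\mc{M}}=(1-\tau^j)\Deg_{\mc{B}}+d_l\tau^j\Rk_{\mc{B}}.
$$
Hence $\hgt(\mc{M})=\hgt(\mc{B})-d_l/j$. Take a prime filtration of the
bigraded module of $\mc{M}$. Each factor is either torsion over $X$, or
a twist and shift of an integral quotient of $\mc{M}$. Torsion sheaves
have rank $0$ and nonnegative degree, and twists and shifts do not
change the height. So some integral quotient of $\mc{M}$ has height
$\geq\hgt(\mc{M})$. Treat the equations in turn, skipping those that
already vanish. The result has height at least
$$
(n+1)\sum_{j\leq e}\frac1j-\sum_ld_l\sum_{j\leq d_le}\frac1j
=i\log e+O(1). \qedhere
$$
\end{proof}

\mni
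For $1\leq\alpha\leq m$ and $1\leq j\leq e$, let $v_{\alpha,j}$ be the
coefficient of $w^j$ in $\xi_\alpha(f(w))$. It is an element of weight
$j$ in $\mc{A}\otimes k(X)$.

\begin{lem} \label{lem-upper}
For $\mc{B}$ as in Lemma \ref{lem-cut}, there is a set $S$ of the
$v_{\alpha,j}$, algebraically independent in $\mc{B}\otimes k(X)$, with
$\hgt(\mc{B})\leq\mu\sum_{v_{\alpha,j}\in S}1/j$.
\end{lem}

\begin{proof}
The algebra $\mc{B}$ is a quotient of $\mc{G}=\mc{A}/(F_{l,j}:j\leq e)$,
the algebra of based $e$-jets of the punctured cone over $X$. Let
$v_{0,j}$ be the coefficient of $w^j$ in $x_0(f(w))/x_0$. Then
$\mc{G}\otimes k(X)$ is the polynomial ring in the $v_{\alpha,j}$,
$0\leq\alpha\leq m$. The graded algebra of $\mc{G}$ for the powers of
the augmentation ideal is $\operatorname{Sym}(\bigoplus_j\mc{P})$. In
the $j$th copy of $\mc{P}$, the class of $v_{\alpha,j}$ is
$d\xi_\alpha\in\Omega_X$ for $\alpha\geq1$, and the class of $v_{0,j}$
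maps to $1\in\OO_X$.

Refine this filtration lexicographically, first by the degrees in the
$e$ copies of $\mc{P}$, and then by the filtrations induced by
\eqref{eq-P}. This filters each $\mc{G}_s$ by subbundles with factors
$\bigotimes_j\operatorname{Sym}^{l_j}\Omega_X$. At the generic point,
refine it further to a multiplicative order on the monomials of each
weight. Call a monomial \textbf{standard} if its image in
$\mc{B}\otimes k(X)$ is not a combination of smaller monomials.

In the induced filtration of $\mc{B}_s$, each factor is a quotient of
some $\bigotimes_j\operatorname{Sym}^{l_j}\Omega_X$, and its rank is the
number of standard monomials belonging to it. By Lemma \ref{lem-ss},
$$
-\deg\mc{B}_s\leq\mu\sum_M|M|.
$$
Here $M$ runs over the standard monomials of weight $s$, and $|M|$ is
the degree of $M$ in the variables with $\alpha\geq1$.

The nonstandard monomials form a monomial ideal. So the standard ones
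are a finite disjoint union of sets $M_0\cdot\{\text{monomials in }S'\}$,
where $S'$ is a set of variables all of whose monomials are standard.
Such a set $S'$ is algebraically independent. On such a piece, the
average of $(1-\tau)|M|$ with weights $\tau^{\text{weight}(M)}$ tends to
the sum of $1/j$ over the $v_{\alpha,j}\in S'$ with $\alpha\geq1$. Take
the piece with the largest sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-jets}]
Choose a nonzero polynomial $G$ vanishing on the image under $\xi$ of
$(J_r\setminus U)\cap\{x_0\neq0\}$. Suppose that the theorem fails. Then
$G(j_r\xi(f))=0$ for every polynomial solution $f$ of $F=0$ with
$x_0(f)\neq0$, over $k$ and hence over every extension. This applies to
the generic point of $\Spec\mc{B}$. By Lemma \ref{lem-ODE}, the set $S$
has at most $(m-\epsilon)N+O(1)$ elements of weight $<N$. Partial
summation and Lemma \ref{lem-upper} give
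$$
\hgt(\mc{B})\leq\mu(m-\epsilon)\log e+O(1).
$$
Since $\mu m=i$, this contradicts Lemma \ref{lem-cut} for large $e$.
\end{proof}

\section{Proof of Theorem \ref{thm-bubble}} \label{sec-bubble}

\mni
We use a finite dimensional slice of the deformations of a base point,
in the spirit of the Grinberg--Kazhdan--Drinfeld theorem, \cite{Dr}. A
dimension count settles index $\geq2$. Index $1$ needs a comparison of
multiplicities. In this section only, we choose the coordinates over an
algebraically closed extension $k'$ of $k$, so that the hyperplane
$x_0=0$ is generic over $k$.

\mni
Let $\gamma$ be an arc in $X^\circ$ over a complete local ring
$(R,\mf{m})$, written as a vector with $\gamma_0=1$. Let
$P\in\mf{m}[t]^{n+1}$ have degree $<\delta$, and consider
\begin{equation} \label{eq-slice}
\Psi=P+t^\delta\big(\gamma+(0,\zeta)\big),\qquad \zeta\in\mf{m}[[t]]^c.
\end{equation}
To first order, $\zeta$ contributes
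$t^{d_l\delta}(\partial F_l/\partial z)(\gamma)\zeta$ to $F_l(\Psi)$, and
the matrix $\partial F/\partial z$ is invertible along $\gamma$. By
successive approximation there is a unique $\zeta$ for which each
$F_l(\Psi)$ is a polynomial in $t$ of degree $<d_l\delta$. Denote by
$Q_\delta(P;\gamma)$ the list of the $\delta\sum d_l$ coefficients of
these polynomials. They are universal power series in the
$(n+1)\delta$ coefficients of $P$. Each coefficient of these series is a
regular function of a finite jet of $\gamma$.

\mni
Now let $\gamma$ be the generic arc of $X_{k'}$, over an algebraically
closed field $\kappa$. \emph{Assume, for the rest of the section, that
there is no generic bubble.} Put
$$
S_\delta=\kappa[[P]]/(Q_\delta(P;\gamma)),\qquad
\Lambda=\kappa[[P_0]],\qquad h=\Psi_0=t^\delta+P_0,
$$
where $P_0$ is the $0$th coordinate of $P$. Let $I\subset S_\delta$ be
generated by the coefficients of the Weierstrass remainder of $\Psi$
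modulo $h$.

\begin{lem} \label{lem-lower}
The index $i$ equals $1$, the ideal $I$ is nilpotent with
$S_\delta/I=\Lambda$, and $S_\delta$ is a free $\Lambda$-module of rank
$$
N_\delta\geq\frac{(d_1\delta)!\cdots(d_c\delta)!}{(\delta!)^n}.
$$
\end{lem}

\begin{proof}
Take a local $\kappa$-homomorphism $S_\delta\to\kappa[[a]]$, and divide
the image of $\Psi$ by the greatest common divisor of its coordinates.
The result is not a bubble, so it is nonzero at the origin. Hence $h$
divides the image of $\Psi$. Thus $I$ vanishes on every formal curve in
$\Spec S_\delta$, and so it is nilpotent. Modulo $P_0$ the remainder of
$\Psi$ is $P$, so $\Lambda\to S_\delta/I$ is surjective. Therefore
$\dim S_\delta\leq\delta$. Krull's theorem gives
$\dim S_\delta\geq i\delta$. So $i=1$ and $S_\delta/I=\Lambda$. Also
$S_\delta$ is a complete intersection that is finite over $\Lambda$,
hence free.

Give $t$ weight $1$, and give the coefficients of $t^j$ in $P$ weight
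$\delta-j$. Then $\Psi$ has weighted order $\geq\delta$, so the
coefficient of $t^j$ in $F_l(\Psi)$ has weighted order
$\geq d_l\delta-j$. The length $N_\delta$ of $S_\delta/(P_0)$ is at
least the product of these orders divided by the product of the weights
of the remaining $n\delta$ variables.
\end{proof}

\mni
For $\delta=1$ and $P_0=0$, write $Q=Q_1$ and regard $P$ as a vector of
length $n$. Then $\Psi/t=(1,u)$, where $u$ has a simple pole with residue
$P$. The series $F(1,u)$ has no regular part, and $Q(P;\gamma)$ lists its
$n$ polar coefficients.

Conversely, let $u\in t^{-1}R[[t]]^n$ have residue $P$, and assume that
$u$ reduces modulo $\mf{m}$ to an arc in $X^\circ$. Let $\gamma_u$ be the
lift of that arc whose coordinates $\xi$ are the regular part of
$\xi(u)$. Let $\mf{b}$ be an ideal containing the regular coefficients
of $F(1,u)$. By uniqueness of $\zeta$, the vector $t(1,u)$ agrees modulo
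$\mf{b}$ with \eqref{eq-slice}. Every polar term contains a factor from
$P$. Hence
\begin{equation} \label{eq-polar}
Q(P;\gamma_u)\equiv\text{the polar coefficients of }F(1,u)
\pmod{\mf{m}\mf{b}}.
\end{equation}

\mni
At the generic arc, the ideal $(Q)$ has colength $N_1$. So
$(P)^\eta\subset(Q)+(P)^{\eta+1}$ for some $\eta$. These assertions
involve finitely many coefficients. Thus there is a dense open
$U\subset J_r\otimes k'$ over $X^\circ$ such that, for every arc over $R$
with jet in $U$, the ring $R[[P]]/(Q)$ is free of rank $N_1$ and is
killed by $(P)^\eta$.

\begin{lem} \label{lem-product}
Let $R$ be the power series ring over a field in $N$ vectors
$P^1,\dots,P^N$. Let $\gamma^1,\dots,\gamma^N$ be arcs over $R$ with jets
in $U$. Then the ideal generated by all $Q(P^j;\gamma^j)$ has colength
$N_1^N$, and it contains the $\eta$th power of every variable.
\end{lem}

\begin{proof}
Take a second set of variables $\wt{P}^j$. The ring
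$T=R[[\wt{P}]]/(Q(\wt{P}^j;\gamma^j))_j$ is free of rank $N_1^N$ over
$R$, hence Cohen--Macaulay. The $\eta$th powers of the new variables
vanish in $T$. So the systems of parameters $P$ and $P-\wt{P}$ agree
modulo nilpotents, and they have the same multiplicity. Thus
$T/(P-\wt{P})$ has the same length as $T/(P)$.
\end{proof}

\begin{lem} \label{lem-sub}
For every $\delta$ we have $N_\delta\leq N_1^\delta$.
\end{lem}

\begin{proof}
Adjoin to $\Lambda$ the roots $t_1,\dots,t_\delta$ of $h$, and let
$\kappa'$ be the fraction field of $\kappa[[t_1,\dots,t_\delta]]$. The
algebra $S'=S_\delta\otimes_\Lambda\kappa'$ has length $N_\delta$.
Expanding $\Psi/h$ at $t_j$ gives a solution $(1,u^j)$ of $F=0$ over
$S'$, with a simple pole of residue $P^j=\Psi(t_j)/h'(t_j)$. The roots
are distinct, so the $P^j$ generate $IS'$. By Lemma \ref{lem-lower},
$S'$ is local with this maximal ideal and with residue field $\kappa'$.
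The reduction of $u^j$ specializes to $\gamma$, so its jet is in $U$. By
\eqref{eq-polar}, $Q(P^j;\gamma_{u^j})=0$ in $S'$. Lift the arcs
$\gamma_{u^j}$ along the surjection
$\kappa'[[P^1,\dots,P^\delta]]\to S'$ and apply Lemma
\ref{lem-product}.
\end{proof}

\begin{lem} \label{lem-Bezout}
We have $N_1<\Theta$, where $\Theta=d_1^{d_1}\cdots d_c^{d_c}$.
\end{lem}

\begin{proof}
Write $e(\cdot)$ for Samuel multiplicity. In a regular local ring with
infinite residue field, for an $\mf{m}$-primary ideal $\mf{c}$ and
$x\in\mf{m}$,
\begin{equation} \label{eq-mult}
e(\mf{c}+(x^\eta))\leq\eta\, e(\mf{c}+(x)).
\end{equation}
Indeed, $\mf{c}+(x)$ has a minimal reduction with all but one generator
in $\mf{c}$. Dividing by these generators preserves $e(\mf{c}+(x))$ and
does not decrease $e(\mf{c}+(x^\eta))$. In dimension one, the inequality
follows from $(\mf{c}+(x))^\eta\subset\mf{c}+(x^\eta)$.

The set $U$ contains the $k$-points of a dense open subset of $J_r$. By
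Theorem \ref{thm-jets}, there is a generically unramified
$g:\PP^1\to X$ over $k$ whose general jets lie in $U$. It is transverse
to the generic hyperplane $x_0=0$. So, in the chart $x_0=1$,
$$
g(w)=g(\infty)+\sum_{j=1}^{e_0}\frac{\rho_j}{w-w_j}.
$$
Choose $T$ general elements $\tau\in k'$. The translates $g(w+\tau)$ have
$N=Te_0$ distinct poles in all, and the jets of each translate at the
poles of the others lie in $U$. Consider the affine space of all
$$
u(w)=g(\infty)+\sum_{\tau,j}\frac{P^{\tau,j}}{w+\tau-w_j},
\qquad\text{with }\sum_\tau P^{\tau,j}=\rho_j\text{ for each }j.
$$
It contains the $T$ translates. Let $\mf{a}$ be generated by the partial
fraction coefficients of all $F_l(1,u)$. For each $l$ there are
$d_lN+1$ of these, of degree $\leq d_l$.

Complete at one translate. The residues at the $N-e_0$ poles of the
other translates are local coordinates. At these points the regular
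coefficients of $F(1,u)$ lie in $\mf{a}$. By \eqref{eq-polar} and
Nakayama's lemma, $\mf{a}$ is generated by an ideal $\mf{c}$ as in Lemma
\ref{lem-product} together with $c_1=ne_0+c$ further elements. The
parameter ideal $\mf{c}$ has multiplicity $N_1^{N-e_0}$, and its integral
closure contains $\mf{m}^\eta$. Applying \eqref{eq-mult} $c_1$ times gives
$$
e(\mf{a})\geq\eta^{-c_1}N_1^{N-e_0}.
$$

Order the generators of $\mf{a}$ by decreasing degree, add to each a
general combination of the later ones, and keep as many as there are
variables. The translates remain isolated zeros, with multiplicity
$\geq e(\mf{a})$. B\'ezout's theorem gives
$$
T\eta^{-c_1}N_1^{N-e_0}\leq d_1\cdots d_c\,\Theta^N.
$$
If $N_1\geq\Theta$, this fails for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bubble}]
Lemmas \ref{lem-lower} and \ref{lem-sub}, with Stirling's formula, give
$N_1\geq\Theta$. This contradicts Lemma \ref{lem-Bezout}.
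\end{proof}

\section{Bubbles Adapted to a Subsheaf} \label{sec-adapt}

\mni
We shall use the following standard form of Hensel's lemma.

\begin{lem} \label{lem-Hensel}
Let $\Psi$ be a solution of $F=0$ over a ring $\Lambda$, and write
$\Delta=\Delta(\Psi)$. There is a vector $\zeta$ of power series over
$\Lambda$ in $\eta=(\eta_0,\dots,\eta_m)$, without constant term, such
that
$$
\Psi\langle\eta\rangle:=\Psi+(\Delta^2\eta,\ \Delta\zeta(\eta))
$$
is a solution of $F=0$.
\end{lem}

\begin{proof}
Let $M=(\partial F/\partial z)(\Psi)$. Taylor expansion gives
$F(\Psi+(\Delta^2\eta,\Delta\zeta))=\Delta M\zeta+\Delta^2H(\eta,\zeta)$,
with $H\in(\eta)+(\zeta)^2$. Solve
$\zeta=-\operatorname{adj}(M)H(\eta,\zeta)$ by iteration.
\end{proof}

\begin{lem} \label{lem-neg}
Let $E$ be a semistable bundle on $X$, and let $W\subset\pi^*E$ be a
subsheaf of rank $s>0$ on $J_r$. Then $\det W\cong\pi^*\OO(b_W)$ with
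$b_W\leq s\mu(E)$.
\end{lem}

\begin{proof}
Since $\pi$ is a tower of affine bundles, $\pi^*$ is an isomorphism on
Picard groups. The bundle $\pi^*(\bigwedge^sE(-b_W))$ has a nonzero
section. The sheaf $\pi_*\OO_{J_r}$ is a direct sum of bundles filtered
by tensor products of symmetric powers of $\Omega_X$. So the tensor
product of $\bigwedge^sE(-b_W)$ with one of these factors has a nonzero
section. By Lemma \ref{lem-ss} it is semistable, of slope
$\leq s\mu(E)-b_W$.
\end{proof}

\mni
For a closed subset $Z\subset J_r$, let $\wt{Z}$ be the closed set of
$r$-jets of the affine cone over $X$ that are based at the vertex or lie
over $Z$. A bubble \textbf{avoids} $Z$ if the pullback of the ideal of
$\wt{Z}$ by the jet $\Psi(t+\tau,a)$ contains a power of $(t,a)$.

\begin{lem} \label{lem-avoid}
If $Z$ has codimension $\geq2$, then some generic bubble avoids $Z$.
\end{lem}

\begin{proof}
Let $\Psi$ be a generic bubble. Call a height one prime of
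$\kappa[[t,a]]$ \emph{bad} if it maps into $\wt{Z}$. The prime $(a)$ is
not bad, so there are finitely many bad primes. Given a bad prime
$\mf{q}$, choose coordinates with $\Psi_0\Delta(\Psi)\notin\mf{q}$. Let
$\beta(t)$ be a vector of $m$ polynomials of degree $r$ with
indeterminate coefficients, and put
$$
\Psi'=\Psi\langle a\Psi_0\cdot(0,\beta(t))\rangle,
\qquad\text{over }\kappa'=\ol{\kappa(\beta)}.
$$
Then $\Psi'\equiv\Psi\pmod a$, $\Psi'_0=\Psi_0$, and
$\xi(\Psi')=\xi(\Psi)+a\Delta^2\beta(t)$. After inverting
$a\Psi_0\Delta$, the $r$-jet of $\xi(\Psi')$ is an invertible affine
function of the coefficients of $\beta$. So it lies in the closure of
$\xi(Z)$ only in codimension $\geq2$. The ring $\kappa'[[t,a]]$ is flat
over $\kappa[[t,a]][\beta]$. Hence every bad prime of $\Psi'$ divides
$\Psi_0\Delta$. Such a prime is defined over $\kappa$, and setting
$\beta=0$ shows that it is bad for $\Psi$. In the same way, a common
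factor of the coordinates of $\Psi'$ would be one for $\Psi$. So $\Psi'$
is a generic bubble with fewer bad primes.
\end{proof}

\mni
A \textbf{family of bubbles} of degree $\delta$ consists of a smooth
affine $k$-variety $V$ and a solution $\Psi\in\OO(V)[[t,a]]^{n+1}$ of
$F=0$, subject to two conditions. First, $\Psi(t,0)=t^\delta\gamma(t)$
with $x_0\Delta$ invertible at $\gamma(0)$. Put $\Pi=t\Delta(\Psi)^2$, and
let $D$ be the order of $\Pi(t,0)$ in $t$. Second, the jet of $[\gamma]$
makes $V$ finite and surjective over an open subset of $J_{D-1}$.

For $\beta\in\Af^m$ put $\Xi(\beta)=\Psi\langle t\Psi_0\cdot(0,\beta)\rangle$.
This is a vector over $\OO(V)[\beta][[t,a]]$, with
$$
\Xi_0=\Psi_0,\qquad\xi(\Xi)=\xi(\Psi)+\Pi\beta,\qquad
\Xi|_{a=0}\equiv t^\delta\gamma\pmod{t^{\delta+1}}.
$$
The variety $V'=V\times_{J_{D-1}}J_{D+r}$ is isomorphic to
$V\times\Af^{m(r+1)}$. The coordinates $\beta_0,\dots,\beta_r$ correspond
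to the jet with $\xi=\xi(\gamma)+\Pi(t,0)\sum\beta_st^s$. For an affine
open $U\subset J_{D+r}$ in the image of $V'$, let $V'_U$ be its inverse
image.

Let $R$ be a complete local $k$-algebra. Substitute in $\Xi$ a point of
$V(R)$, an element $a\in\mf{m}_R$, and a vector $\beta(t)\in R[[t]]^m$.
The Taylor coefficients of $\beta(t)$ determine a point $v\in V'(R)$. If
$v$ lies over $U$, the resulting vector in $R[[t]]^{n+1}$ is a
\textbf{member} of the family, with \textbf{parameter} $v$.

\begin{prop} \label{prop-adapt}
Let $E$ be a semistable subbundle of $\OO_X(b)^\rho$, and let
$W\subset\pi^*E$ be a nonzero saturated subsheaf on $J_r$. There exist a
family of bubbles, a dense affine open $U\subset J_{D+r}$, a row vector
$\ell\in\OO(V'_U)^\rho$, a power $q$ of $p$, and a saturated subsheaf
$W'\subset\pi^*E^{(q)}$ on $J_{D+r}$, with the following properties. Over
$U$, both $W$ and $W'$ are subbundles, and $W'\subsetneq W^{(q)}$.
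Moreover:
\begin{enumerate}
\item[(a)] The coordinates of every member generate an ideal containing
a power of $a$.
\item[(b)] Consider a member over $R$, and a homomorphism from $R$ to a
DVR $O$ taking $a$ to a nonzero nonunit. Let $\ol{v}$ be the parameter
over the residue field of $O$. Let $\sigma\in O[[t]]^\rho$ lie
generically in the pullback of $W$ by the $r$-jet of the member. If
$\sigma$ reduces to $t^\nu\sigma_0(t)$ with $\ell(\ol{v})\sigma_0(0)\neq0$,
then $\nu\geq\delta(b-\mu(E))$.
\item[(c)] For every geometric point $u$ of $U$ and every
$\sigma\in W(u)$ with $\sigma^{(q)}\notin W'(u)$, some $v\in V'_U$ over
$u$ has $\ell(v)\sigma\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
The locus $Z$ where $W$ is not a subbundle has codimension $\geq2$. Take a
generic bubble avoiding $Z$. By Artin approximation,
\cite[Theorem 1.10]{Artin}, it is congruent, modulo any given power of
$(t,a)$, to a solution in the Henselization of $\kappa[t,a]$ at the
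origin. A close approximation still avoids $Z$, and $\gamma$ keeps its
$(D-1)$-jet. Its coefficients lie in a finitely generated $k$-subalgebra
of $\kappa$. The spectrum of this algebra dominates $J_{D-1}$, and
avoidance holds on a dense open subset. Take a closed point of the
generic fiber in this open subset, and shrink its closure. This gives a
family of bubbles over a variety $V$, all avoiding $Z$.

Put $\Lambda=\OO(V'_U)[[t,a]]$. Consider the universal jet, obtained from
$\Xi$ by substituting $t+\tau$ for $t$ and $\sum\beta_s\tau^s$ for
$\beta$. The pullback of the ideal of $\wt{Z}$ has finite colength at the
points of $V'$ where all $\beta_s$ vanish. By semicontinuity this holds
at the generic point of $V'$. So, for $U$ small enough, this ideal
contains a power of $(t,a)$ in $\Lambda$. The jet of a member is the image
of the universal jet under the homomorphism $\Lambda\to R[[t]]$ that sends
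$\beta_s$ to the $s$th Hasse derivative of $\beta(t)$. This proves (a).

On $\Spec\Lambda\setminus\{t=a=0\}$, the vector $\Xi$ trivializes
$\OO(1)$, and $W$ pulls back to a subbundle of $\OO^\rho$, say of rank
$s$. Its sections form a reflexive submodule of $\Lambda^\rho$. This
module is free over the two-dimensional regular local ring
$\Lambda_{(t,a)}$. Choose $s$ sections that form a basis there, and let
$G$ be the matrix with these columns. After shrinking $U$, the maximal
minors of $G$ generate an ideal containing a power of $(t,a)$.

Over $\Lambda_{(t,a)}$, the vector of these minors is a unit times the
pullback of the Pl\"ucker map
$\pi^*\OO(b_W)\to\bigwedge^s\pi^*\OO(b)^\rho$. On $a=0$, the vector $\Xi$
is $t^\delta$ times a vector that is nonzero at $t=0$. The corresponding
jet at $t=0$ is the generic point of $J_r$. Hence the minors of
$G|_{a=0}$ vanish to order exactly $\delta(sb-b_W)$. By Lemma
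\ref{lem-neg}, the largest elementary divisor $t^N$ of $G|_{a=0}$
satisfies
$$
N\geq\delta(b-b_W/s)\geq\delta(b-\mu(E)).
$$
By Smith normal form, there is a row vector $\wt{\ell}$ over $\Lambda$
with $\wt{\ell}G\equiv0\pmod{(a,t^N)}$, whose value $\ell$ at $t=a=0$ is
nonzero on the fiber of $W$ at the generic point of $V'$.

In (b), the punctured spectrum of $O[[t]]$ maps to the complement of
$\{t=a=0\}$. So $\sigma=G\sigma'$ with $\sigma'$ regular on the punctured
spectrum, and thus $\sigma'\in O[[t]]^s$. The reduction of
$\wt{\ell}\sigma$ is therefore divisible by $t^N$. By hypothesis it has
order exactly $\nu$. This proves (b).

Finally, intersect the kernels of $\ell(v)$ on $W$, over all $v$ in the
geometric generic fiber of $V'\to J_{D+r}$. The result is a proper
subspace that is Galois invariant. It is defined over a finite, purely
inseparable extension of $k(J_{D+r})$. So one of its Frobenius twists is
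the generic fiber of a saturated subsheaf $W'\subset\pi^*E^{(q)}$.
Property (c) holds at the generic point. By constructibility it holds
after shrinking $U$.
\end{proof}

\section{Proof of Theorem \ref{thm-SRC}} \label{sec-SRC}

\mni
Fix finitely many families of bubbles from Proposition \ref{prop-adapt},
each with its open set $U$; they will be specified below. By Theorem
\ref{thm-jets}, choose $g:\PP^1\to X$ whose general jets lie in all of
these open sets. Write $g=(g_0,\dots,g_n)$ with
$g_\alpha\in H^0(\PP^1,\OO(e_0))$.

\mni
A \textbf{marking} $I$ is a finite set of distinct points $w_j\in k$, each
equipped with one of the families $(V_j,\Psi_j)$ and with a $k$-point
$v_j$ of $V'_{j,U}$ over the jet of $g$ at $w_j$. Near $w_j$ we write
$t=w-w_j$. Put $e_I=e_0+\sum\delta_j$ and
$h^0=\prod(w-w_j)^{\delta_j}$. Complete the smooth variety
$$
\prod_{j\in I}(V_j\times\Af^1_{a_j})\times H^0(\PP^1,\OO(e_I))^m
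$$
at the point given by the $v_j$, by $a_j=0$, and by
$(y_1,\dots,y_m)=h^0\cdot(g_1,\dots,g_m)$. Let $h$ be the product of the
Weierstrass polynomials of the $\Psi_{j,0}(w-w_j,a_j)$, and put
$y_0=hg_0$. Define $R_I$ to be the quotient of the completed local ring by
the conditions
\begin{align}
y_\alpha&\equiv(y_0/\Psi_{j,0})\Psi_{j,\alpha}
 \pmod{\Psi_{j,0}\Pi_j}\quad\text{at each }w_j, \label{eq-glue}\\
y_\alpha&\equiv hg_\alpha\pmod{\Delta(g)^2}\quad\text{on }\PP^1,
 \label{eq-parent}
\end{align}
for $1\leq\alpha\leq m$. Note that $y_0/\Psi_{j,0}$ is a unit at $w_j$.

\begin{lem} \label{lem-RI}
\begin{enumerate}
\item[(a)] The vector $y$ extends uniquely to a solution
$f_I\in H^0(\PP^1_{R_I},\OO(e_I))^{n+1}$ of $F=0$ lifting $h^0g$. At $w_j$
it is a unit times a member of the $j$th family.
\item[(b)] Every component of $\Spec R_I$ has dimension $\geq|I|-c_0$, with
$c_0$ independent of $I$.
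\item[(c)] For $I'=I\sqcup\{j\}$, the ring $R_{I'}/(a_j)$ is the local
factor at $v_j$ of the finite $R_I$-algebra
$R_I\otimes_{\OO(U)}\OO(V'_{j,U})$ defined by the jet of $f_I$ at $w_j$.
Over this ring, $f_{I'}=(w-w_j)^{\delta_j}f_I$.
\end{enumerate}
\end{lem}

\begin{proof}
Away from the $w_j$ and the zeros of $\Delta(g)$, the projection $y$ from
the cone is \'etale along $h^0g$. So $z$ lifts uniquely there, modulo every
power of the maximal ideal. At $w_j$, condition \eqref{eq-glue} says that
$y$ is a unit times the $y$-part of $\Xi_j(\beta(t))$ for some $\beta(t)$.
Since $\xi$ is \'etale at $g(w_j)$, this multiple of $\Xi_j(\beta(t))$
reduces to $h^0g$. At a zero of $\Delta(g)$, condition \eqref{eq-parent}
gives a local solution $(hg)\langle\eta\rangle$ with
$\eta\in\mf{m}[[t]]^{m+1}$. By uniqueness on the punctured formal
neighborhoods, $z$ is regular at all of these points. This proves (a).

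There are $m(e_I+1)+\sum(mD_j+1)$ parameters. By Weierstrass division there
are $\sum m(\delta_j+D_j)+2m\deg\Delta(g)$ equations. Krull's theorem gives
(b).

When $a_j=0$, condition \eqref{eq-glue} says that $y$ is divisible by
$(w-w_j)^{\delta_j}$, and that the quotient has the same $(D_j-1)$-jet of
$\xi$ as $\gamma_j$. The other conditions are unchanged by this division.
This proves (c).
\end{proof}

\mni
A \textbf{state} is a marking $I$ together with a minimal prime $\mf{p}$ of
$R_I$. Its \textbf{defect} is $|I|-\dim R_I/\mf{p}$, which is at most $c_0$.
An index $j$ is \textbf{inactive} if $a_j\in\mf{p}$. Divide $f_I$ by
$(w-w_j)^{\delta_j}$ for each inactive $j$. Every component of the base
locus in $\PP^1_{R_I/\mf{p}}$ meets the closed fiber at an active point
$w_j$, so it lies in $\{a_j=0\}$ by Proposition \ref{prop-adapt}(a). Thus we
get a morphism $f:\PP^1\to X$ over $\operatorname{Frac}(R_I/\mf{p})$, of
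degree $e_0+\sum_{j\text{ active}}\delta_j$.

Among the states of maximal defect, call those with the fewest inactive
indices \textbf{extremal}. We also call their morphisms $f$ extremal.

\begin{lem} \label{lem-step}
Let $f$ be extremal. Choose one of the families, of degree $\delta$, a
general point $w_j\in k$, and a geometric point $\ol{v}$ of $V'_U$ over the
jet of $f$ at $w_j$. Then there is an extremal $f'$ of degree
$\deg f+\delta$, defined over the fraction field of a DVR $O$, that
specializes to $(w-w_j)^\delta f$. At $w_j$ it is a unit times a member as in
Proposition \ref{prop-adapt}(b), whose parameter specializes to $\ol{v}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem-RI}(c), the point $\ol{v}$ determines a marking
$I'=I\sqcup\{j\}$ and a prime $\mf{q}$ of $R_{I'}$, minimal over $(a_j)$,
with $\dim R_{I'}/\mf{q}=\dim R_I/\mf{p}$. Let $\mf{p}'\subset\mf{q}$ be a
minimal prime. If $\mf{p}'=\mf{q}$, the defect increases, which is
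impossible. So $a_j\notin\mf{p}'$, and $\mf{q}/\mf{p}'$ has height one. The
defect is unchanged, and no index becomes inactive. By extremality the
inactive indices stay the same. Take $O$ dominating
$(R_{I'}/\mf{p}')_{\mf{q}}$ in its fraction field.
\end{proof}

\mni
Call the passage from $f$ to $f'$ a \textbf{step}. Let $E\subset\OO_X(b)^\rho$
be a subbundle with $b\geq0$, and let $S'\subset f'^*E$ be a line subbundle.
It is given by a vector $\sigma$ of binary forms over $O$ of degree
$b\deg f'-\deg S'$, with nonzero reduction $\phi\sigma_0$. Here $\phi$ is a
form and $\sigma_0$ has no zeros. The vector $\sigma_0$ defines a line
subbundle $S_0\subset f^*E$, and
\begin{equation} \label{eq-deg}
\deg S'=\deg S_0+b\delta-\deg\phi.
\end{equation}
Write $M_E(f)$ for the largest degree of a summand of $f^*E$. Then
\begin{equation} \label{eq-crude}
M_E(f')\leq M_E(f)+b\delta.
\end{equation}
The \textbf{gap} of $f^*E$ is the difference $2M_E(f)-M_{\bigwedge^2E}(f)$ of
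the two largest degrees. It is infinite if $E$ has rank $1$.

\mni
Now assume that $E$ is semistable. Apply Proposition \ref{prop-adapt}
repeatedly, starting with $W_0=E$ on $J_0=X$. This gives subsheaves
$W_s\subset\pi^*E^{(q_s)}\subset\pi^*\OO(q_sb)^\rho$ of strictly decreasing
ranks, ending with $0$, and a family of bubbles for each nonzero $W_s$. Call
these the \textbf{families of} $E$. They are chosen before $g$.

\begin{prop} \label{prop-lower}
Let $E$ be semistable with $\mu(E)<0$, and assume that the families of $E$ are
among the fixed families. There is a constant $C_E$ with the following
property. If $f$ is extremal and the gap of $f^*E$ exceeds $C_E$, then some
sequence of steps, of total degree $\delta$ with $1\leq\delta\leq C_E$, leads
to an extremal $f'$ with
\begin{equation} \label{eq-goal}
M_E(f')\leq M_E(f)+\tfrac12\mu(E)\delta.
\end{equation}
\end{prop}

\begin{proof}
The \textbf{level} of a line subbundle $S\subset f^*E$ is the largest $s$ such
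that $S^{(q_s)}$ lies in $W_s$ along the generic jet of $f$. If the gap is
positive, there is a unique $S$ of degree $M_E(f)$. Let $s$ be its level. By
Proposition \ref{prop-adapt}(c), for general $w_j\in k$ the family of $W_s$ has
a point $\ol{v}$ such that $\ell(\ol{v})$ is nonzero on $S(w_j)^{(q_s)}$. Take
the corresponding step, of degree $\delta_j$. Let $S'$ be a line subbundle of
maximal degree on the new curve, with specialization $S_0$. There are three
cases.
\begin{enumerate}
\item If $S_0\neq S$, then by \eqref{eq-deg}, $M_E$ drops by at least the gap
minus $b\delta_j$.
\item If $S_0=S$ and $S'$ has level $s$, apply Proposition \ref{prop-adapt}(b)
to $\sigma^{(q_s)}$. It gives $\deg\phi\geq\delta_j(b-\mu(E))$. By
\eqref{eq-deg}, $M_E$ drops by at least $|\mu(E)|\delta_j$.
\item Otherwise $S_0=S$ and $S'$ has level $<s$, since containment in each
$W_{s'}$ is preserved by specialization. Then $M_E$ grows by at most
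$b\delta_j$.
\end{enumerate}

Let $\delta_*$ be the largest degree of a family of $E$. Choose an integer $T$
with
$$
\tfrac12T|\mu(E)|\geq\rk(E)\,(b-\mu(E))\,\delta_*.
$$
Repeat the step, stopping as soon as \eqref{eq-goal} holds or after $T$ steps.
Before we stop, $M_E$ has dropped by a bounded amount, and $M_{\bigwedge^2E}$
has grown by a bounded amount by \eqref{eq-crude}. So for $C_E$ large the gap
stays large, and case (1) would give \eqref{eq-goal} at once. If case (1) never
occurs, the level never increases, so case (3) occurs fewer than $\rk E$ times.
After $T$ steps the change in $M_E$ is then at most
$\mu(E)\delta+\rk(E)(b-\mu(E))\delta_*$. Since $\delta\geq T$, this gives
\eqref{eq-goal}.
\end{proof}

\mni
It remains to lower all summands of $f^*\Omega_X$ together. We follow the
gradient of a convex potential, as in Blackwell's approachability argument,
\cite{Bl}.

\begin{proof}[Proof of Theorem \ref{thm-SRC}]
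Write $f^*\Omega_X=\bigoplus\OO(\lambda_s)$ with
$\lambda_1\geq\dots\geq\lambda_m$, and put $L_s=\lambda_1+\dots+\lambda_s$.
Apply \eqref{eq-crude} to the exterior powers of $\Omega_X$. This gives $C>0$,
depending only on $X$, such that steps of total degree $\delta$ raise each $L_s$
by at most $C\delta$. Choose an integer $N$ with
$$
\tfrac12\mu(N-m^2)-mC\geq\tfrac14\mu N.
$$
For nonnegative integers $\nu=(\nu_1,\dots,\nu_m)$, put $|\nu|=\sum s\nu_s$ and
$E_\nu=\bigotimes_s(\Omega_X^s)^{\otimes\nu_s}$. This bundle is semistable of
slope $-\mu|\nu|$, and $M_{E_\nu}(f)=\sum\nu_sL_s$. Take as the fixed families
those of all $E_\nu$ with $0<|\nu|\leq N$. Let $C'$ bound the constants
$C_{E_\nu}$.

For a small $\epsilon>0$ and an extremal $f$, define
$$
\Phi(\lambda)=\sum_s\exp(\epsilon\lambda_s),\qquad
\theta_s=\frac{\exp(\epsilon\lambda_s)}{\Phi(\lambda)},\qquad
\nu_s=\lfloor N(\theta_s-\theta_{s+1})\rfloor,
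$$
with $\theta_{m+1}=0$. Then $N-m^2\leq|\nu|\leq N$. If $s<m$ and $\nu_s>0$, then
$1/N\leq\theta_s-\theta_{s+1}\leq\epsilon(\lambda_s-\lambda_{s+1})$. So the gap of
$f^*E_\nu$ is at least $1/(\epsilon N)$, which exceeds $C'$ for small $\epsilon$.
Proposition \ref{prop-lower} gives an extremal $f'$, of splitting type
$\lambda'$, and $1\leq\delta\leq C'$, with
\begin{equation} \label{eq-two}
L'_s-L_s\leq C\delta,\qquad
\sum_s\nu_s(L'_s-L_s)\leq-\tfrac12\mu|\nu|\delta.
\end{equation}

The differences $L'_s-L_s$ may be very negative, so we truncate them. Put
$L''_s=\max(L'_s,\,L_s-NC'(C+\mu))$, and let $\lambda''$ be the vector with these
partial sums. Both inequalities \eqref{eq-two} hold for $L''$, and
$\lambda''-\lambda$ is bounded independently of $f$ and $\epsilon$. Since
$\lambda'$ is decreasing and $L''\geq L'$, convexity and Abel summation give
$$
\Phi(\lambda'')-\Phi(\lambda')\geq
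\epsilon\sum_s\exp(\epsilon\lambda'_s)(\lambda''_s-\lambda'_s)\geq0.
$$
Abel summation and the choice of $N$ also give
$$
\sum_s\theta_s(\lambda''_s-\lambda_s)
=\sum_s(\theta_s-\theta_{s+1})(L''_s-L_s)
\leq\frac{\delta}{N}\Big(-\frac{\mu|\nu|}{2}+mC\Big)\leq-\frac{\mu}{4}.
$$
By Taylor's formula,
$$
\Phi(\lambda')\leq\Phi(\lambda'')\leq
\big(1-\epsilon\mu/4+O(\epsilon^2)\big)\Phi(\lambda),
$$
with a constant independent of $f$. Fix $\epsilon$ so that this factor is $<1$.
By iteration we reach an extremal $f$ with $\Phi(\lambda)<1$. Then every
$\lambda_s$ is negative, so $f$ is very free. It is defined over an extension of
$k$. Since very freeness is open on the scheme of morphisms, there is also a
very free curve over $k$.
\end{proof}

\section{Proof of Theorem \ref{thm-WA}} \label{sec-WA}

\mni
Now $k$ has any characteristic, and $X$ is the generic fiber of $X_B$, over
$K=k(B)$. Let $\ol{B}$ be the smooth projective model of $B$. We are given
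points $x_v\in X(K_v)$ for $v\in\Sigma$. Since $X(K)$ is nonempty by the
Tsen--Lang theorem, we may enlarge $\Sigma$. Thus we assume that $\Sigma$ is
nonempty, that it contains $\ol{B}\setminus B$, and that $X_B$ is smooth over the
complement of $\Sigma$. By Theorem \ref{thm-SRC}, every fiber over this
complement is separably rationally connected. At each place, $t$ is a local
parameter of $\ol{B}$, and the equations $F_l$ are scaled to be integral.

\mni
We use the following standard consequence of the smoothing of combs.

\begin{thm}\cite[II.7.9, II.7.10.1, IV.3.9]{K}, cf.\ \cite{HT} \label{thm-comb}
Let $C$ be a smooth projective curve, and let $Y\to C$ be a smooth
quasi-projective morphism whose general fiber is projective and separably
rationally connected. For every section $\nu$ and every effective divisor $A$ on
$C$, there is a section $\nu'$ that agrees with $\nu$ on $A$ and has
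$H^1(C,\nu'^*T_{Y/C}(-A))=0$.
\end{thm}

\mni
For a smooth projective curve $C$ finite over $\ol{B}$, a finite collection of
points of $X$ over distinct completions of $k(C)$ is \textbf{approximable} if it
lies in the closure of $X(k(C))$.

\begin{lem} \label{lem-patch}
Let $\mc{C}$ be a flat projective curve over $k[[a]]$ with a morphism to $\ol{B}$.
Assume that the closed fiber $C_0$ is integral and finite over $\ol{B}$. Let
$S\subset C_0$ be a finite set containing the singular points and the points over
$\Sigma$. For $s\in S$, let $\Psi_s\in\wh{\OO}_{\mc{C},s}^{\,n+1}$ be a solution of
$F=0$ that is nonzero on each branch of $C_0$. Assume that the resulting local
points on the normalization $C$ of $C_0$ are approximable. Then, for every
$N\geq1$, there is a line bundle on $\mc{C}$ with a vector $f$ of sections such
that $F(f)=0$ and, in suitable trivializations, $f\equiv\Psi_s\pmod{t^N}$ for all
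$s\in S$.
\end{lem}

\begin{proof}
Choose coordinates so that all the local points lie in $X^\circ$. For
$\beta\in\wh{\OO}_{\mc{C},s}^{\,m}$, put
$$
\Xi_s(\beta)=\Psi_s\langle t^N\Psi_{s,0}\cdot(0,\beta)\rangle,\qquad
\Pi_s=t^N\Delta(\Psi_s)^2.
$$
Then $\Xi_s(\beta)\equiv\Psi_s\pmod{t^N}$ and
$\xi(\Xi_s(\beta))=\xi(\Psi_s)+\Pi_s\beta$. Since $\xi$ is \'etale, every
$\nu\in X(k(C))$ close enough to the local points equals $[\Xi_s(\beta_s)]$ modulo
$a$, for some $\beta_s$.

Let $\mc{T}$ be the torsion-free sheaf on $C_0$ that equals $\nu^*T_{X_B/B}$ away
from $S$, and whose completion at $s$ is $\Pi_s\wh{\OO}_{C_0,s}^{\,m}$ in the basis
$\partial/\partial\xi$. We can arrange that $H^1(C_0,\mc{T})=0$. Indeed, by N\'eron
smoothening, \cite[Section 3.1]{BLR}, $\nu$ is a section of a smooth model
$Y\to C$ that agrees with the pullback of $X_B$ away from $S$. Let $A$ be a large
divisor supported over $S$. For every $\nu'$ that agrees with $\nu$ on $A$, the
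pushforward of $\nu'^*T_{Y/C}(-A)$ is a subsheaf of finite colength in the
corresponding sheaf $\mc{T}$. Now replace $\nu$ by the section of Theorem
\ref{thm-comb}.

Modulo successive powers of $a$, we construct a $B$-morphism from
$\mc{C}\setminus S$ to $X_B$ and vectors $\beta_s$, such that the morphism agrees
with $[\Xi_s(\beta_s)]$ on the punctured formal neighborhood of each $s$. The
vectors $\beta_s$ lift to the next order. So does the morphism, because its source
is affine and its target is smooth there. The obstruction to making the lifts agree
lies in $H^1(C_0,\mc{T})=0$. At each order, glue the pullback of $\OO(1)$ to the
trivial bundles at the points $s$ by means of $\Xi_s(\beta_s)$. This gives a formal
line bundle with $n+1$ sections. It is algebraic by Grothendieck's existence
theorem.
\end{proof}

\mni
Sections with prescribed jets form a $k$-scheme that is locally of finite type. So
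it always suffices to construct them over $k((a))$. The next lemma is weak
approximation at good places, \cite{HT}, \cite{RS}, in the form that we need.

\begin{lem} \label{lem-good}
An approximable collection on $C$ remains approximable after adding arbitrary local
points at finitely many further places that do not lie over $\Sigma$.
\end{lem}

\begin{proof}
Let $\nu\in X(k(C))$ be close to the collection. Let $x$ be a new local point at
$s$, where $C$ has local parameter $t'$. The fiber at $s$ contains a very free curve
taking $[1,0]$ and $[0,1]$ to the reductions of $\nu$ and $x$, \cite[IV.3.9]{K}. It
lifts to a curve $\phi$ over $k[[t']]$ with $\phi(1,0)=\nu$ and $\phi(0,1)=x$. Write
$\phi$ as a vector of binary forms, and put $\Psi_s=\phi(t'^N,a)$. This represents
$\nu$ modulo $a$, and over $k((a))$ it has the same jet as $x$ modulo $t'^N$. At the
original places and at the places over $\Sigma$, take $\Psi_s=\nu$. Apply Lemma
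\ref{lem-patch} to $C\times\Spec k[[a]]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-WA}]
First we find a multisection. Choose coordinates with all $x_v\in X^\circ$, and
choose $\xi^0\in K^m$ close to every $\xi(x_v)$. Let $\phi\in K^\times$ vanish to
high order on $\Sigma$, and let $\psi\in K$ be nonconstant and regular on $\Sigma$.
Impose in turn the equations
$$
\xi_\alpha=\xi^0_\alpha+\phi\cdot(c_\alpha+c'_\alpha\psi),\qquad 1\leq\alpha\leq m,
$$
with $c_\alpha,c'_\alpha\in k$ general. By Bertini's irreducibility theorem,
\cite[Th\'eor\`eme 6.3]{Jou}, they cut out a single closed point of $X^\circ$. Its
residue field $L$ is separable over $K$, since $\xi$ is \'etale. By Hensel's lemma
there are embeddings $L\to K_v$ taking this point close to $x_v$. Replace each $x_v$
by this nearby point.

Next we degenerate the multisection. Fix a place $\infty\notin\Sigma$, and put
$A=\OO(\ol{B}\setminus\{\infty\})$. Let $\theta$ be a primitive element of $L$ that is
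integral over $A$, with minimal polynomial $P_0\in A[T]$ and with images
$\theta_v\in K_v$. Approximate the factors $T-\theta_v$ and $P_0/(T-\theta_v)$ at all
$v\in\Sigma$. This gives a monic $P_1\in A[T]$ close to $P_0$, with a simple root
$\theta'\in A$ close to every $\theta_v$. Now add to $\theta$ an element of $A$ that is
very small on $\Sigma$ and has a very large pole at $\infty$. The approximations
persist, and $P_0$ acquires a coefficient with a larger pole than any coefficient of
$P_1$. So
$$
P_\lambda=(1-\lambda)P_0+\lambda P_1
$$
defines a flat curve $\mc{C}\subset\ol{B}\times\PP^1$ over $k[[\lambda]]$ whose closed
fiber is integral with function field $L$. By Newton's method, $P_\lambda$ has a root
$\theta_v(\lambda)\in k[\lambda][[t]]$ with $\theta_v(0)=\theta_v$ and
$\theta_v(1)=\theta'$.

At a point $s$ of the closed fiber over $\Sigma$, Newton's method also gives a root of
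$P_0$ in $\wh{\OO}_{\mc{C},s}$ that is close to $T$ and equal to $T$ modulo $\lambda$.
This maps $L$ to $\wh{\OO}_{\mc{C},s}[1/t]$. Clearing denominators in our $L$-point
gives a solution $\Psi_s$. Along the branch $T=\theta_v(\lambda)$ it represents $x_v$.
At the remaining singular points, let $\Psi_s$ be the pullback of any formal section of
$X_B$. By Lemma \ref{lem-good}, the hypothesis of Lemma \ref{lem-patch} holds. We
obtain a solution
$$
f\in\big((k((\lambda))\otimes_kA)[T]/(P_\lambda)\big)^{n+1}
$$
of $F=0$ such that each $f(\theta_v(\lambda))$ is nonzero and represents a point with
the same jet as $x_v$, to the required order. Once we bound the poles of $f$ at
$\infty$ and fix its orders along these branches, these conditions are finitely many
equations and inequations over $k(\lambda)$ in the coefficients of $f$. So they have a
solution $f$ over a finite extension of $k(\lambda)$. Complete this extension at a place
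over $\lambda=1$, and write the completion as $k((a))$.

Let $\theta(a)\in K[[a]]$ be the root of $P_\lambda$ lifting $\theta'$. In $K_v[[a]]$ it
equals $\theta_v(\lambda)$. Multiply $f$ by a power of $a$ so that $f(\theta(a))$ lies in
$K[[a]]^{n+1}$ and has nonzero reduction. This reduction is a point $x'\in X(K)$. The
vectors
$$
\Psi_v=f(\theta_v(\lambda))\in k[[t,a]]^{n+1},\qquad v\in\Sigma,
$$
all represent the single global point $x'$ modulo $a$. Over $k((a))$ they have the
required jets. Apply Lemma \ref{lem-patch} once more, to $\ol{B}\times\Spec k[[a]]$ with
$S=\Sigma$ and $N$ large. This gives a section over $k((a))$ with the required jets, and
hence one over $k$.
\end{proof}

\end{document}
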